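# Supersingular primes on all Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Elkies's theorem on the infinitude of supersingular primes to every Shimura curve over every totally real field, with no restriction on the genus, the level or the reduction at bad primes. We also show that the real place required by Elkies can be replaced by a single supersingular prime of degree one. Consequently, over any number field, 100% of elliptic curves have infinitely many supersingular primes.

## 1. Introduction

Terakado, Xue and Yu [TXY] fix a prime $p$ and count the superspecial points of a Shimura curve modulo $p$. We study the global question: does a fixed algebraic point reduce to the supersingular locus for infinitely many $p$?

**Previous results.** For non-CM points, infinitude was known in the following cases.

- Elkies [E1, E2]: elliptic curves over fields with a real embedding, and those for which the norm of $j-1728$ has a prime factor $\equiv1 \pmod 4$ with odd exponent.
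- Jao [J]: rational points of $X_0(p)/w_p$ for $p=3,5,7,11,13,19$, under a condition at $p$.
- Baba–Granath [BG], Sadykov [Sa] and Chen [C2]: certain abelian surfaces with quaternionic multiplication (QM) of discriminant $6$, $21$ or $33$.
- Li–Mantovan–Pries–Tang [LMPT]: basic reduction for Jacobians of $y^5=x(x-1)(x-t)$, under conditions on the field of moduli, at $5$ and at infinity.
- Chen [C1]: certain Kuga–Satake varieties, including Mumford fourfolds attached to eight cubic fields.

All these results concern particular curves of genus zero.

**New results.** Call a prime of a number field $k$ *of degree one* if the completion of $k$ there is $\mathbb Q_p$.

**Theorem A.** *Let $A$ be an abelian variety over a number field $k\subset\mathbb C$ whose Mumford–Tate domain has dimension one. Suppose $A_{\mathbb C}$ is isogenous to its complex conjugate, as happens if $k\subset \mathbb R$. Then $A$ has basic reduction at infinitely many primes. If $A_{\mathbb C}$ has no factor of Albert type IV, these reductions are supersingular.*

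Here "basic" means that the Newton polygon is that of Kottwitz's basic class for the Mumford–Tate datum. Theorem A covers:

- all non-CM $\mathbb Q$-curves;
- all abelian surfaces over real number fields whose geometric endomorphism algebra is a quaternion algebra;
- all Mumford fourfolds over real number fields;
- all non-CM Jacobians in the family of [LMPT] whose field of moduli is a real number field.

**Theorem B.** *Let $k$ be any number field. Let $A/k$ be an elliptic curve (put $\Delta=1$), or an abelian surface with an action over $k$ of a maximal order in an indefinite quaternion $\mathbb Q$-algebra of discriminant $\Delta$. If $A$ has good supersingular reduction at one prime of degree one not dividing $6\Delta$, then it has superspecial reduction at infinitely many primes.*

**Corollary C.** *For every number field $k$, the pairs $(a,b)\in\mathcal O_k^2$ for which $y^2=x^3+ax+b$ has infinitely many supersingular primes have density one.*

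Both theorems follow from Theorem 1 below. We do not settle the conjecture for every elliptic curve over a totally imaginary field. For example, a curve over $\mathbb Q(i)$ with a rational point of order $4$ never satisfies the hypothesis of Theorem B.

**Method.** As in Elkies's work, we combine CM points with quadratic reciprocity. As in [J, Sa, BG], we position CM points using Hecke's equidistribution theorem. There are three further ingredients.

1. We use one fixed rational function whose divisor lies in the Hecke orbit of the given point, in place of class polynomials. This removes the genus restriction.
2. Auxiliary primes in the conductor of the CM points make the Hilbert symbols at unwanted places trivial. No model at a bad prime is needed.
3. A supersingular prime of degree one admits the same uniformization as a real place, so one argument treats both.

## 2. Shimura curves and the main theorem

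We use the conventions of [YZZ, §3.1]. Let $F$ be a totally real field, with adeles $\mathbb A$ and absolute Galois group $\Gamma_F$. Let $\Sigma$ be a finite set of places of odd cardinality containing all real places. Let $\mathbb B$ be the quaternion $\mathbb A$-algebra ramified exactly at $\Sigma$, and put $G=\mathbb B_f^\times/\mathbb A_f^\times$. For a place $v$, let $B(v)$ be the quaternion $F$-algebra whose invariants differ from those of $\mathbb B$ exactly at $v$.

For each compact open $U\subset G$ there is a smooth projective curve $X_U/F$. At every real place $v$, its non-cuspidal complex points are
$$B(v)^\times\backslash(\mathbb C-\mathbb R)\times G/U .$$
Complex conjugation acts on the first factor [Sh]. Cusps occur only if $F=\mathbb Q$ and $\Sigma=\{\infty\}$.

Let $X$ be the inverse limit of the sets of non-cuspidal points of $X_U(\bar F)$. It has commuting actions of $\Gamma_F$ on the left and $G$ on the right. We use the following standard facts; see [Ca], [CV, §3] and [YZZ].

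**(F1) Components.** Suppose $\sigma z=zn$ with $z\in X$, $\sigma\in\Gamma_F$ and $n\in G$. Then $\sigma$ and $\operatorname{nrd}(n)$ have the same image in $\mathbb A^\times/F^\times\mathbb A^{\times2}$ under class field theory. This is the reciprocity law for connected components.

**(F2) CM points.** A point $z\in X$ is CM exactly when its stabilizer in $G$ is nontrivial. The stabilizer is then $i_z(E^\times)/F^\times$, for a CM quadratic extension $E/F$ and an embedding $i_z:E\to\mathbb B_f$. For each CM extension $E$ that embeds in $\mathbb B_f$, these points form one $G$-orbit. For $\sigma\in\Gamma_F$ we have $\sigma z=zn$ with
$$n\,i_z(e)\,n^{-1}=i_z(\sigma e)\qquad(e\in E).$$
The group $\Gamma_E$ acts through $i_z$ and the reciprocity map of $E$.

Only finitely many points of $X_U$ are *elliptic*, meaning that their lifts have nontrivial stabilizer in $U$.

**(F3) Reduction.** Suppose $\mathfrak p\notin\Sigma$ and $U=\mathrm{PGL}_2(\mathcal O_{\mathfrak p})U^{\mathfrak p}$. Then $X_U$ has a natural model over $\mathcal O_{\mathfrak p}$, smooth when $U^{\mathfrak p}$ is small, with finitely many supersingular points. Supersingular reduction is preserved by the prime-to-$\mathfrak p$ part of $G$. A CM point has supersingular reduction if $\mathfrak p$ is inert in its field. For fixed $U$, almost all these models are localizations of one smooth projective model.

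Fix a non-CM point $x\in X$. Define a finite extension $K/F$ and a continuous homomorphism $\rho:\Gamma_K\to G$ by
$$\Gamma_K=\{\sigma\in\Gamma_F:\sigma x\in xG\},\qquad \sigma x=x\rho(\sigma).$$
Thus $K$ is the field of definition of the Hecke orbit of $x$. It is contained in the field of definition of the image of $x$ on any $X_U$. A place of $K$ above $v$ has *degree one over $F$* if the completion is $F_v$.

**Definition.** A *seed* for $x$ is either a real place of $K$, or a finite place of degree one over $F$, lying above some $v\notin\Sigma$, such that:

1. the $v$-component of $\rho(\Gamma_K)$ lies in $\mathrm{PGL}_2(\mathcal O_v)$;
2. $x$ has supersingular reduction at this place;
3. the prime-to-$v$ part of $\rho$ is unramified at this place and kills the square of Frobenius.

**Theorem 1.** *If $x$ has a seed, then $x$ has supersingular reduction at infinitely many primes of $K$ of degree one over $F$.*

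## 3. Uniformization at real and supersingular places

Let $v$ be real, or finite and outside $\Sigma$. Fix an embedding $\bar F\to\bar F_v$. Let $L=F_v(\sqrt\delta)$ be $\mathbb C$ in the first case and the unramified quadratic extension in the second. Let $\kappa$ generate $\operatorname{Gal}(L/F_v)$. Put
$$J=B(v)^\times/F^\times,\qquad D=\{\eta\in B(v)\otimes F_v:\ \operatorname{trd}\eta=0,\ \eta^2=\delta\}.$$
The group $(B(v)\otimes F_v)^\times$ acts transitively on $D$ by conjugation, written $j\cdot\eta$.

Let $G^v$ be the prime-to-$v$ part of $G$, so $G^v=G$ for real $v$. For finite $v$, all levels in this section have $U_v=\mathrm{PGL}_2(\mathcal O_v)$. Let $Y$ be the set of non-cuspidal points of $\varprojlim_{U^v}X_U(L)$, required to have supersingular reduction if $v$ is finite.

**Proposition 2.**

(a) *There is a $G^v$-equivariant bijection $Y=J\backslash(D\times G^v)$, and $\kappa[\eta,b]=[-\eta,b]$.*

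(b) *Suppose $\eta\in D$ is an $F_v$-multiple of some $y\in B(v)$. Then $[\eta,b]$ is the image of a CM point with field $E=F(y)$, and its stabilizer is $b^{-1}(E^\times/F^\times)b$. All its $\Gamma_F$-conjugates have the form $[\eta,b']$.*

(c) *Suppose $[\xi,b]$ has trivial stabilizer, and a nonzero rational function $g$ on $X_U$ has order $m$ there. Let $\omega$ be an invertible quaternion anticommuting with $\xi$. As $\varepsilon\to0$ in $F_v^\times$, the quantity*
$$\varepsilon^{-m}\,g\big([(1+\varepsilon\omega)\cdot\xi,\,b]\big)$$
*has a nonzero limit if $v$ is real, and has eventually constant valuation if $v$ is finite.*

(d) *For finite $v$, every supersingular point is rational over the quadratic extension of the residue field. It is the reduction of a CM point whose field is inert at $v$.*

*Proof.* For real $v$ we have $D\cong\mathbb C-\mathbb R$. Parts (a) and (b) are the complex uniformization and (F2). Part (c) holds because the uniformization is a local isomorphism at $\xi$ and $\omega\xi-\xi\omega\ne0$.

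Now let $v$ be finite, with uniformizer $\pi$ and residue cardinality $q$. Let $\breve{\mathcal O}$ be the completed maximal unramified extension of $\mathcal O_v$. We recall the uniformization of the supersingular locus, after dividing by the centre ([Ca, §§5, 6, 11]; see also [RZ, Ch. 6] and [YZZ, Ch. 8]).

For small $U^v$, the completion over $\breve{\mathcal O}$ along this locus is
$$J\backslash(\mathcal M\times G^v/U^v).$$
Here $\mathcal M$ consists of two copies of the Lubin–Tate deformation disc of the formal $\mathcal O_v$-module of height two. The group $B(v)_v^\times/F_v^\times$ acts on $\mathcal M$, and elements whose reduced norm has odd valuation exchange the discs. Frobenius acts by a semilinear automorphism $\kappa$ of $\mathcal M$, which commutes with this action and exchanges the discs. Since $J$ is discrete in $G^v$, we obtain
$$Y=J\backslash\big(\mathcal M(\breve{\mathcal O})^{\kappa^2}\times G^v\big).$$

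Fix $\eta\in D$. Let $\mathcal O_\eta\subset\mathcal O_B$ be the maximal orders of $F_v(\eta)\subset B(v)_v$. By [Gr], each disc has a unique $\breve{\mathcal O}$-point fixed by $\mathcal O_\eta^\times$, the canonical lift. Its endomorphism ring modulo $\pi^n$ is
$$\mathcal O_\eta+\pi^{n-1}\mathcal O_B. \tag{1}$$
So the orbit of one canonical lift is identified with $D$. Both $\kappa$ and $\eta\mapsto-\eta$ exchange the two fixed points of $\mathcal O_\eta^\times$. Hence $\kappa$ acts on $D$ by $-1$.

By (1), the orbit $D$ meets $q^{2(n-1)}$ classes modulo $\pi^n$ in each disc. The fixed points of $\kappa^2$ meet at most this many. Indeed, if two fixed points have coordinates differing by $c\pi^n$, then $c\equiv ac^{q^2}\pmod\pi$, where $a$ is the linear coefficient of $\kappa^2$. Thus the compact set $D$ is dense in $\mathcal M(\breve{\mathcal O})^{\kappa^2}$, and so equals it. This proves (a).

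For (b), choose a CM point $z$ with field $E$ such that $i_z(\mathcal O_{E,v})\subset M_2(\mathcal O_v)$. The normalizer of this unramified torus lies in $U_v$. By (F2) and (F3), the point $zU_v$ belongs to $Y$, and its conjugates are $G^v$-translates of it. Write $zU_v=[\eta',b']$. Comparing stabilizers shows that $\eta'$ is a multiple of an element of $B(v)$ generating a copy of $E$. By Skolem–Noether, $\eta'\in J\cdot\eta$, which proves (b).

For (c), formula (1) shows that the coordinates of $\xi$ and $(1+\varepsilon\omega)\cdot\xi$ differ by an element of valuation $\operatorname{val}(\varepsilon)+\text{constant}$. The map from the rigid disc to $X_U$ is étale at $\xi$, so (c) follows.

Finally, (d) follows from (b) and the fact that $\kappa^2$ preserves each disc. ∎

## 4. Proof of Theorem 1

Suppose that $x$ has a seed above $v$, but only finitely many supersingular primes of degree one over $F$. Choose a compact open subgroup $U=\prod U_{\mathfrak p}$ containing $\rho(\Gamma_K)$, with $U_v=\mathrm{PGL}_2(\mathcal O_v)$ if $v$ is finite. Call a prime $\mathfrak p$ *standard* if $\mathfrak p\nmid 2$, $\mathfrak p\neq v$, $\mathfrak p\notin\Sigma$ and $U_{\mathfrak p}=\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$.

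### 4.1. The reflection attached to the seed

Use an embedding $\bar F\to\bar F_v$ inducing the seed. By the definition of a seed, $x$ gives a point of $Y$. After conjugating the embedding $J\to G^v$, we may write this point as $[\xi,1]$.

Let $\phi\in\Gamma_K$ be complex conjugation or Frobenius at the seed. Then $[-\xi,1]=[\xi,\rho^v(\phi)]$. Hence there is an element
$$\gamma\in J\cap U^v\quad\text{with}\quad\gamma\cdot\xi=-\xi .$$
Represent $\gamma$ by $\omega\in B(v)$. It anticommutes with $\xi$, so it has trace zero. Put $d_0=\operatorname{nrd}\omega=-\omega^2$. The structure of $B(v)$ gives the following.

- If $v$ is real, then $d_0$ is negative at $v$ and positive at the other real places.
- If $v$ is finite, then $d_0$ is totally positive and has odd valuation at $v$.

Let $R=F[\omega]$, and let $T$ be the torus $R^\times/F^\times$. Put $\mathcal V=G^v/U^v$, with base point $o$. At a standard prime, the corresponding factor of $\mathcal V$ is the vertex set of the Bruhat–Tits tree. If that prime splits in $R$, the vertices fixed by $\gamma$ are exactly those on the apartment of $T$.

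### 4.2. A function with divisor in the Hecke orbit

Fix a standard prime $\mathfrak q_0$ split in $R$. Let $\mathsf T$ be the Hecke correspondence at $\mathfrak q_0$, which sends a vertex to the sum of its neighbours. It is its own transpose. Let $(x)$ be the divisor of the closed point of $X_U$ below $x$.

**Lemma 3.** *There are a monic $P\in\mathbb Z[t]$ and a rational function $g$ on $X_U$, defined over $F$, such that $\operatorname{div}g=P(\mathsf T)(x)$ and $g=1$ at all cusps. For $b\in\mathcal V$, the order of $g$ at $[\xi,b]$ is the coefficient of $b$ in $P(\mathsf T)o$.*

*Proof.* The geometric Picard group is an extension of a free abelian group of finite rank by an abelian variety. Endomorphisms of either are integral over $\mathbb Z$. So some monic $P_1(\mathsf T)$ kills the Picard group. By Hilbert 90, $P_1(\mathsf T)(x)=\operatorname{div}g_1$ with $g_1$ defined over $F$.

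Choose a monic $P_2$ such that $P_2(\mathsf T)$ kills the free abelian group on the cusps. Put $g(z)=g_1(P_2(\mathsf T)z)$, evaluating $g_1$ multiplicatively on divisors. This gives the first assertion, with $P=P_1P_2$.

Since $U\supset\rho(\Gamma_K)$, only one geometric point of $(x)$ lies in the image of $xG$. Since $x$ has trivial stabilizer, the map $b\mapsto[\xi,b]$ is injective on $\mathcal V$. This gives the second assertion. ∎

### 4.3. Reciprocity

The elements of $B(v)$ anticommuting with $\omega$ form a plane, whose completion at $v$ contains $\xi$. Choose $y$ in this plane close enough to $\xi$ that $y^2\in\delta F_v^{\times2}$. Then $E=F(y)$ is a CM field and $E_v=L$. For each place $u$ of $F$, let $\chi_u:F_u^\times\to\{\pm1\}$ be the norm residue character of $E/F$, and let $\Gamma_u$ be a decomposition group.

Choose a finite set $S$ of places containing:

- the real places, all nonstandard primes, and $\mathfrak q_0$;
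- the primes ramified in $E$;
- all primes below the supersingular primes of $x$ of degree one over $F$.

Enlarge $S$ so that the models in (F3) come from a smooth projective model over $\mathcal O_{F,S}$. Enlarge it again so that $\operatorname{div} g$ is horizontal on this model and its distinct geometric points have distinct reductions.

Let $W$ be a finite $\Gamma_F$-set, with an equivariant map $\varphi$ to the CM points of $X_U$ with field $E$. Put
$$N(W)=\prod_{a\in W}g(\varphi(a))\in F^\times .$$
The value $\chi_u(N(W))$ is a product of contributions from the $\Gamma_u$-orbits in $W$. Call an orbit *active* if its stabilizers act nontrivially on $E$. An inactive orbit contributes $1$, because the corresponding product is a norm from a local field containing $E$.

**Lemma 4.** $\prod_{u\in S}\chi_u(N(W))=1$.

*Proof.* By Hilbert reciprocity, it suffices to prove $\chi_u(N(W))=1$ for $u\notin S$. We may assume $u$ is inert in $E$. It is then enough to show that $g(\varphi(a))$ is a unit for each $a$ in an active orbit.

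Suppose it is not. Then $\varphi(a)$ has the same reduction as a point $x'$ of $\operatorname{div}g$. This reduction is supersingular by (F3), so it is rational over the quadratic extension of the residue field.

The local field of definition of $a$ does not contain $E_u$, so its residue degree is odd. The common reduction is therefore rational over the residue field itself. As the points of $\operatorname{div}g$ have distinct reductions, $x'\in X_U(F_u)$.

But $x'$ is a Hecke translate at $\mathfrak q_0$ of a conjugate of $x$. So $K$ has a place above $u$, of degree one over $F$, at which $x$ is supersingular. This contradicts the choice of $S$. ∎

### 4.4. A CM orbit with few active places

Let $F(S,2)\subset F^\times/F^{\times2}$ be the finite group of classes with even valuation outside $S$. It contains $-1$ and $d_0$. By Chebotarev's theorem, there is a finite set $\mathcal L$ of primes outside $S$, all split in $R$, such that
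$$d\in F(S,2),\quad -d\in F_\ell^{\times2}\ \text{ for all }\ell\in\mathcal L\quad\Longrightarrow\quad d\in\{-1,d_0\}. \tag{2}$$
Indeed, for each class other than $1$ and $-d_0$, choose a prime at which that class is a nonsquare and $-d_0$ is a square.

Let $z$ be a CM point and $\ell$ a standard prime. Scale a nonzero trace-zero element of the image of $i_z$ to a primitive matrix $y_z\in M_2(\mathcal O_\ell)$. Put
$$e_\ell(z)=\operatorname{val}_\ell(\det y_z).$$
This depends only on the image of $z$ in $X_U$. It is Galois invariant, because Galois conjugate points have the same stabilizer.

We have the implication
$$e_\ell(z)>0,\quad n\in\mathrm{GL}_2(\mathcal O_\ell),\quad ny_z=-y_zn\quad\Longrightarrow\quad-\det n\in F_\ell^{\times2}. \tag{3}$$
To see this, note that $y_z$ is a nonzero nilpotent modulo $\ell$, and $n$ preserves its kernel. Since $n$ has trace zero, its eigenvalues modulo $\ell$ are $\pm\alpha$ with $\alpha$ in the residue field.

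At each $\ell\in\mathcal L\cup\{\mathfrak q_0\}$, choose a basis of $\mathcal O_\ell^2$ in which $\omega$ is diagonal. Then $y$ is antidiagonal. Let $\lambda_\ell$ be the difference of the valuations of its two entries. By weak approximation, we may conjugate $y$ by an element of $R^\times$ to make all $\lambda_\ell$ as large as we wish. This preserves $y^2$ and the relation $y\omega=-\omega y$.

Let $\eta_0\in D$ be a multiple of $y$. Number the vertices $o_n$ of the apartment at $\mathfrak q_0$, with $o_0=o$, so that
$$e_{\mathfrak q_0}([\eta_0,o_n])=|\lambda_{\mathfrak q_0}-2n|.$$
Let $m=\deg P$, and let $Z\subset X_U(\bar F)$ be the Galois orbit of $[\eta_0,o_m]$. Taking the $\lambda_\ell$ large, we ensure that:

- **(Z1)** $Z$ contains no elliptic point;
- **(Z2)** $e_\ell>0$ on $Z$ for every $\ell\in\mathcal L$;
- **(Z3)** if $|n|\le m$ and $[\eta_0,o_n]\in Z$, then $n=m$.

**Lemma 5.** *If $Z$ has an active orbit at $u\in S$, then either $u=v$, or $F=\mathbb Q$ and $u=\infty$.*

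*Proof.* There are a lift $z\in X$ of a point of $Z$ and an element $\sigma\in\Gamma_u$, nontrivial on $E$, such that $\sigma z=zn$ with $n\in U$. By (F1),
$$\operatorname{nrd}(n)\equiv d\,c\pmod{\mathbb A^{\times2}},\qquad d\in F^\times,\quad c\in F_u^\times .$$
Thus $d\in F(S,2)$, and $d$ is positive at every real place other than $u$.

By (F2), $n$ anticommutes with $i_z(y)$. So (Z2), (3) and (2) show that $d$ is $-1$ or $d_0$ modulo squares.

If $d=-1$, then $u$ is the only real place of $F$. If $d=d_0$ and $v$ is real, then $d$ is negative at $v$, so $u=v$. If $d=d_0$ and $v$ is finite, then $d$ has odd valuation at $v$ while $\operatorname{nrd}(n)$ has even valuation there. Again $u=v$. ∎

### 4.5. The remaining local points

Let $u$ be one of the places allowed by Lemma 5, and apply Proposition 2 at $u$. The active orbits in $Z$ are its $F_u$-rational points.

A point $z=[\eta,b]\in Z$ is $F_u$-rational exactly when some $\gamma_z\in B(u)^\times/F^\times$ satisfies
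$$\gamma_z\cdot\eta=-\eta,\qquad\gamma_zb=b.$$
Given the representative $(\eta,b)$, the element $\gamma_z$ is unique by (Z1). By (2) and (3), its reduced norm is $-1$ or $d_0$ modulo squares. Call this class the *type* of $z$.

Type $-1$ forces $F=\mathbb Q$, $u=\infty$ and $B(u)=M_2(\mathbb Q)$. If $u\ne v$, then only type $-1$ can occur, since $\operatorname{nrd}\gamma_z<0<d_0$.

Let $z_1,\dots,z_r$ be the points of type $d_0$ at $v$. By Proposition 2(b), we can write $z_i=[\eta_0,b_i]$. Represent $\gamma_{z_i}$ by a quaternion $\omega_i$ with $\omega_i^2=\omega^2$. Both $\omega_i$ and $\omega$ anticommute with $y$. By Skolem–Noether, an inner automorphism fixes $y$ and sends $\omega_i$ to $\omega$. We may therefore choose $b_i$ so that $\gamma_{z_i}=\gamma$.

Let $s\in J$ be the class of $y$. It fixes $\eta_0$, commutes with $\gamma$, and acts on $T$ by inversion. We claim that
$$\mathcal B:=\{b\in\mathcal V:\ \gamma b=b,\ [\eta_0,b]\in Z\}=\{b_1,sb_1,\dots,b_r,sb_r\},$$
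with no repetitions.

Indeed, two elements of $\mathcal B$ giving the same point have the form $b$ and $eb$, with $e\in E^\times/F^\times$. Then $\gamma$ and $e^{-1}\gamma e=\gamma e^2$ both fix $b$. By (Z1), $e^2=1$, so $e\in\{1,s\}$. Also $sb\ne b$ by (Z1). This proves the claim.

For $t\in T(F_v)$, the element $t\cdot\eta_0$ anticommutes with $\omega$. So $[t\cdot\eta_0,b]$ is $F_v$-rational for each $b\in\mathcal B$. Away from the zeros and poles of its factors, define
$$f(t)=\prod_{b\in\mathcal B}g([t\cdot\eta_0,b])=\prod_{i=1}^r g([t\cdot\eta_0,b_i])\,g([t^{-1}\cdot\eta_0,b_i])\ \in F_v^\times. \tag{4}$$

The elements $\xi$ and $\eta_0$ anticommute with $\omega$ and have the same square. Hence $\xi\eta_0^{-1}\in R\otimes F_v$ has norm one. By Hilbert 90, $\xi=t_0\cdot\eta_0$ for some $t_0\in T(F_v)$.

If $v$ is real, we may take $t_0$ in the identity component of $T(F_v)\cong\mathbb R^\times$. To arrange this, replace $\eta_0$ by $-\eta_0=\gamma\cdot\eta_0$ if necessary. This changes neither $Z$ nor $\mathcal B$.

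**Lemma 6.** *In every neighbourhood of $t_0$, the function $\chi_v\circ f$ takes each of the values $\pm1$ on a nonempty open set.*

*Proof.* Suppose $b\in\mathcal B$ and $g$ has a zero or pole at $[\xi,b]$. By Lemma 3, $b$ lies in the tree at $\mathfrak q_0$, within distance $m$ of $o$. Since $\gamma b=b$, we have $b=o_n$ with $|n|\le m$. By (Z3), $b=o_m$.

The vertex $o_m$ does lie in $\mathcal B$, and its coefficient in $P(\mathsf T)o$ is $1$ because $P$ is monic. Therefore
$$\sum_{b\in\mathcal B}\operatorname{ord}_{[\xi,b]}g=1 .$$
The character $\chi_v$ is the sign if $v$ is real, and the parity of the valuation otherwise. Proposition 2(c) now gives
$$\chi_v\big(f((1+\varepsilon\omega)t_0)\big)=\text{constant}\cdot\chi_v(\varepsilon)$$
for small $\varepsilon\neq0$. ∎

### 4.6. The contradiction

Let $Q$ be a finite set of primes outside $S\cup\mathcal L$, all split in $R$. Let $W_Q$ be the preimage of $Z$ in the curve with additional Iwahori level at $Q$. By (Z1), an element of $W_Q$ is a point of $Z$ together with a neighbouring vertex at each prime of $Q$. Let $\varphi:W_Q\to X_U(\bar F)$ be the degeneracy map that moves to these neighbours.

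An active orbit of $W_Q$ lies over an active orbit of $Z$. At the places allowed by Lemma 5, $\Gamma_u$ acts on $W_Q$ through $\operatorname{Gal}(E_u/F_u)$. Lemmas 4 and 5 therefore give
$$\prod_u\ \prod_{a\in W_Q(F_u)}\chi_u\big(g(\varphi(a))\big)=1, \tag{5}$$
where $u$ runs over those places. The $F_u$-rational points above $z\in Z(F_u)$ correspond to choices of neighbours fixed by $\gamma_z$. There are two such neighbours at each prime of $Q$.

**Case 1: $R$ is a field.** Take $Q=\{\mathfrak q\}$.

First consider a point $z=[\eta,b]$ of type $-1$. Then $F=\mathbb Q$ and $\mathfrak q=(q)$. Choose coordinates in which $\gamma_z$ is diagonal. The two points above $z$ map to points
$$[\operatorname{diag}(q,1)^{\pm1}\cdot\eta,\ b'],$$
where $b'$ belongs to the finite set $\operatorname{diag}(\hat{\mathbb Z}^\times,1)b$. These points approach the cusps as $q\to\infty$. Since $g=1$ at the cusps, they contribute $1$ to (5) for large $q$.

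Now consider the points of type $d_0$. Let $U_T\subset T(\mathbb A_f^v)$ be the compact open subgroup fixing all $b_i$, and let $\Omega\subset T(F_v)$ be any nonempty open set. By Hecke's theorem [La, XV §5], the classes of uniformizers at split primes of $R$ are equidistributed in the compact group $T(F)\backslash T(\mathbb A)/U_T$.

Hence, for infinitely many split primes $\mathfrak q$, there is $t\in T(F)\cap\Omega$ with the following two properties. It translates the apartment at $\mathfrak q$ by one step, and it fixes each $b_i$ at every other prime.

The two $\gamma$-fixed neighbours of $b_i$ are then $t^{\pm1}b_i$, and
$$[\eta_0,t^{\pm1}b_i]=[t^{\mp1}\cdot\eta_0,b_i].$$
By (4), for $\mathfrak q$ large, equation (5) says that $\chi_v(f(t))=1$. Since $\Omega$ was arbitrary, this contradicts Lemma 6.

**Case 2: $R$ is split.** Here $d_0=-1$ modulo squares, so $F=\mathbb Q$ and $v=\infty$. Every real point of $Z$ is one of the $z_i$. Identify $T$ with $\mathbb G_m$.

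Choose an integer $M$ such that the elements of $\hat{\mathbb Z}^\times$ congruent to $1$ modulo $M$ fix all $b_i$. Take $Q=\{q_1,q_2\}$ with distinct large primes $q_1\equiv q_2\equiv1\pmod M$. The four real points above $z_i$ map to $[t\cdot\eta_0,b_i]$, with
$$t=(q_1/q_2)^{\pm1}\quad\text{or}\quad t=(q_1q_2)^{\pm1}.$$
The last two are close to cusps and contribute $1$. So (5) says that $f(q_1/q_2)>0$.

By the prime number theorem in arithmetic progressions, these ratios are dense in $\mathbb R_{>0}$. This again contradicts Lemma 6, and proves Theorem 1. ∎

## 5. Proofs of the applications

### Proof of Theorem A

Let $H$ be the Mumford–Tate group of $A$, and let $h$ be its Hodge structure. The homomorphism $h$ is nontrivial on each $\mathbb Q$-simple factor of $H^{\rm ad}$, and the domain has dimension one. Therefore
$$H^{\rm ad}=\operatorname{Res}_{F/\mathbb Q}(B^\times/F^\times),$$
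where $F$ is totally real and $B$ is a quaternion algebra split at exactly one real place $v$. Embed $F$ in $\bar{\mathbb Q}\subset\mathbb C$ by $v$.

The variety $A$ is the fibre at an algebraic point $x'$ of an abelian scheme over a connected Shimura curve $X'$ for $H$, of neat level. For suitable $U$, this curve is finite over a component of the non-cuspidal part of $X_U$. The point $x'$ maps to the image of a non-CM point $x=[\xi,1]\in X$.

An isogeny from $A_{\mathbb C}$ to its conjugate gives a rational automorphism of $H_1(A_{\mathbb C},\mathbb Q)$ conjugating $h(z)$ to $h(\bar z)$. This automorphism normalizes $H$. The induced automorphism of $H^{\rm ad}$ preserves the unique noncompact real factor. It is therefore $F$-linear, hence inner.

So some $\gamma\in B^\times/F^\times$ sends $\xi$ to $-\xi$. Thus complex conjugation preserves $xG$, and $K$ has a real place. By Theorem 1, $x$ is supersingular at places $\mathfrak P$ of $\bar{\mathbb Q}$ above infinitely many rational primes.

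Discard finitely many rational primes, so that the abelian scheme, the point $x'$ and the finite flat map of curves all extend to integral models. By Proposition 2(d), $x$ is congruent modulo $\mathfrak P$ to a CM point $z$ whose field $E$ is inert at $\mathfrak P|_F$. By flatness, $z$ has a preimage $z'\in X'$ congruent to $x'$. Thus $A$ has the same reduction as the CM abelian variety at $z'$.

By the Shimura–Taniyama formula, the Newton cocharacter of this reduction is the average of the Hodge cocharacter $\mu_{z'}$ under the decomposition group at $\mathfrak P$. This group contains an element that fixes $F$ and acts nontrivially on $E$. Such an element negates the image of $\mu_{z'}$ in $\operatorname{Res}_{F/\mathbb Q}(E^\times/F^\times)$. The average is therefore central in $H$, so the reduction is basic.

If $A_{\mathbb C}$ has no factor of type IV, the connected centre of $H$ consists of scalars. All slopes then equal $1/2$. ∎

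### Proof of Theorem B

The CM case follows from Deuring's theorem. Otherwise, a full level structure on $A$ gives a non-CM point $x\in X$, with $F=\mathbb Q$ and $K\subset k$. On $\Gamma_k$, the homomorphism $\rho$ is the projectivized Tate representation. We check that the given prime, lying above $p$, induces a seed.

It has degree one, and condition 2 holds by hypothesis. Frobenius has reduced norm $p$. Its reduced trace is divisible by $p$ and has absolute value at most $2\sqrt p$. Since $p\geq5$, its square is $-p$ (compare [TXY, §3]). Together with good reduction, this gives condition 3.

The $p$-divisible group of $A$ is a one-dimensional formal group of height two over $\mathbb Z_p$, or the square of one in the QM case. Inertia acts irreducibly on the $p$-torsion of such a group [Se, §§1.9–1.11]. It therefore fixes exactly one point of the tree of $\mathrm{PGL}_2(\mathbb Q_p)$, namely the standard vertex. The compact group $\rho(\Gamma_K)_p$ fixes some point of the tree and contains the image of inertia. So it fixes the standard vertex, which is condition 1.

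Theorem 1 now gives infinitely many supersingular primes. Away from $\Delta$, a supersingular QM surface is superspecial [TXY, §3]. ∎

### Proof of Corollary C

We count pairs $(a,b)$ in expanding cubes, with respect to a $\mathbb Z$-basis of $\mathcal O_k$. For each $p\ge5$ there is a supersingular elliptic curve over $\mathbb F_p$, and it has at least $(p-1)/6$ short Weierstrass equations.

Let $\mathcal P$ be a finite set of primes $p\geq5$ that split completely in $k$, and choose a prime of $k$ above each. By Theorem B and the Chinese remainder theorem, the exceptional pairs have upper density at most
$$\prod_{p\in\mathcal P}\Big(1-\frac{p-1}{6p^2}\Big).$$
The sum of $1/p$ over completely split primes diverges, so this product tends to $0$ as $\mathcal P$ grows. ∎

## References

- [BG] S. Baba, H. Granath, *Primes of superspecial reduction for QM abelian surfaces*, Bull. London Math. Soc. 40 (2008).
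- [Ca] H. Carayol, *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).
- [C1] F. Chen, *Infinitely many supersingular primes for some Mumford's abelian fourfolds*, arXiv:2511.06654.
- [C2] F. Chen, *Superspecial primes for QM abelian surfaces over real number fields*, arXiv:2511.07814.
- [CV] C. Cornut, V. Vatsal, *CM points and quaternion algebras*, Doc. Math. 10 (2005).
- [E1] N. Elkies, *The existence of infinitely many supersingular primes for every elliptic curve over $\mathbb Q$*, Invent. Math. 89 (1987).
- [E2] N. Elkies, *Supersingular primes for elliptic curves over real number fields*, Compositio Math. 72 (1989).
- [Gr] B. Gross, *On canonical and quasi-canonical liftings*, Invent. Math. 84 (1986).
- [J] D. Jao, *Supersingular primes for points on $X_0(p)/w_p$*, arXiv:math/0408065.
- [La] S. Lang, *Algebraic Number Theory*, 2nd ed., Springer, 1994.
- [LMPT] W. Li, E. Mantovan, R. Pries, Y. Tang, *Infinitely many primes of basic reduction for some abelian fourfolds*, arXiv:2511.05322.
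- [RZ] M. Rapoport, Th. Zink, *Period Spaces for $p$-divisible Groups*, Ann. of Math. Studies 141, 1996.
- [Sa] M. Sadykov, *Two results in the arithmetic of Shimura curves*, Ph.D. thesis, 2004.
- [Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
- [Sh] G. Shimura, *On the real points of an arithmetic quotient of a bounded symmetric domain*, Math. Ann. 215 (1975).
- [TXY] Y. Terakado, J. Xue, C.-F. Yu, *Superspecial points on Shimura curves*, arXiv:2608.16036.
- [YZZ] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier Formula on Shimura Curves*, Ann. of Math. Studies 184, 2013.
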